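\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Op}[thm]{Open Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\moi}{moi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ac}{ac}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fj}{\mathfrak j}

\begin{document}

\title[Igusa zeta functions in arbitrarily many variables]{Igusa zeta functions in arbitrarily many variables and convolutions of morphisms}
\author{Claude}
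\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finiteness theorem of Stillman type for Igusa local zeta functions. Consider all ideals generated in degree at most $d$, in any number of variables, with any number of generators and over any $p$-adic field. The real parts of the poles of their zeta functions form a closed discrete set, and the orders of the poles are bounded on every right half-plane. In particular, the motivic oscillation index takes finitely many values below any given bound, and the strong monodromy conjecture in a right half-plane reduces to boundedly many variables. We also answer a question of K.~H.~Nguyen on convolutions of morphisms from singular varieties. For locally complete intersections with rational singularities, an explicit number of factors, independent of the dimension, gives an $FRS$ morphism. For a fixed number of equations of degree $D$, the optimal number is $D^{\Theta(D)}$, whereas it is polynomial in $D$ for smooth varieties.
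\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $L$ be a $p$-adic field, with ring of integers $\cO$, uniformizer $\varpi$ and residue field of cardinality $q$. To a polynomial $f\in L[x_1,\dots,x_n]$, a Schwartz--Bruhat function $\Phi$ and a character $\chi$ of $\cO^\times$, one associates the Igusa local zeta function
\[
\cZ_f(s,\chi,\Phi)=\int_{L^n}\Phi(x)\,\chi(\ac f(x))\,|f(x)|^s\,|dx| .
\]
It is a rational function of $q^{-s}$ \cite{Igusa}. Its poles govern the number of zeros of $f$ modulo $\varpi^m$ and the decay of the exponential sums of $f$. For an ideal $\cI=(f_1,\dots,f_M)$ of $\cO[x_1,\dots,x_n]$, one defines $\cZ_\cI(s,\Phi)$ by integrating $\Phi\cdot\max_i|f_i|^s$. In \cite{Ng}, Nguyen used the first non-trivial poles of these functions to study the motivic oscillation index of $\cI$, and applied it to point counting and to convolutions of morphisms.

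In the circle method and in Waring type problems, the degree is fixed and the number of variables is large. The usual description of the poles is poorly suited to this range. It uses the numerical data of a log resolution, and the resulting list of candidates depends on $n$. A priori, new poles could keep appearing in a fixed strip as $n$ grows. We show that this does not happen.

\subsection{The theoretical goals and ideas}
Our first result compares an arbitrary polynomial with one in boundedly many variables. We write $b_f$ for the Bernstein--Sato polynomial of $f$.

\begin{thmA}
Let $d,B$ be positive integers. There are integers $k_0,N_0$, depending only on $d$ and $B$, with the following property. Let $K$ be a field of characteristic zero, let $n\geq1$, and let $f\in K[x_1,\dots,x_n]$ be non-constant of degree at most $d$. Then there is a polynomial $F$ over $K$, of degree at most $d$ and in at most $k_0$ variables, such that:
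\begin{itemize}
\item[(i)] $b_F$ divides $b_f$.
\item[(ii)] For every $p$-adic field $L\supset K$ and all $\chi,\Phi$, every pole $s_0$ of $\cZ_f(s,\chi,\Phi)$ with $\Re(s_0)>-B$ is a pole, of at least the same order, of $\cZ_F(s,\chi,\phi)$ for some Schwartz--Bruhat function $\phi$.
\item[(iii)] Every such pole has order at most $k_0$ and satisfies $q^{Ns_0+\nu}=1$ for some integers $1\leq N,\nu\leq N_0$.
\end{itemize}
\end{thmA}

No prime is excluded, and there is no assumption on the singularities of $f$. For ideals, the number of generators plays no role either.

\begin{cor}\label{ideals}
Given $d$ and $B$, there are a finite set $\Sigma\subset\mathbb Q_{>0}$ and positive integers $e,N$ such that the following assertions hold.
\begin{itemize}
\item[(i)] Let $L$ be a $p$-adic field and let $\cI\neq0$ be an ideal of $\cO[x_1,\dots,x_n]$ generated in degree at most $d$. Every pole $s_0$ of $\cZ_\cI(s,\Phi)$ with $\Re(s_0)\geq-B$ has order at most $e$ and satisfies $-\Re(s_0)\in\Sigma$.
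\item[(ii)] If $X$ is the scheme defined by such an ideal, then
\[
q^{-mn}\,\#X(\cO/\varpi^m)=\sum_{\alpha\in\Sigma}P_\alpha(m)\,q^{-\alpha m}+O_{L,\cI}(q^{-Bm}),
\]
where each $P_\alpha$ is a polynomial of degree less than $e$ on every residue class modulo $N$.
\item[(iii)] For ideals generated in degree at most $d$ over rings of integers of number fields, every motivic oscillation index $\moi^{(r)}_{K,Z}(\cI)$ which lies in $(0,B]$ belongs to $\Sigma$.
\end{itemize}
\end{cor}

To prove Theorem A, we write $f=F(g_1,\dots,g_k)$, where $k$ is bounded and the $g_i$ are forms of very large rank. This regularization goes back to Schmidt \cite{Sch}, and it underlies the solution of Stillman's conjecture by Ananyan and Hochster \cite{AH}. Kazhdan and Ziegler \cite{KZ} showed that maps of large rank have fibers with rational singularities. We need a finer analytic property: the push-forward of a smooth measure by $g=(g_1,\dots,g_k)$ has a density so regular that it can serve as a test function for $|F|^s$ throughout the half-plane $\Re(s)>-B$.

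The constants obtained in this way are very large. For the log canonical threshold, a different argument gives an explicit bound.

\begin{thmB}
Let $K$ be an algebraically closed field of characteristic zero. Let $\cI\neq0$ be an ideal of $K[x_1,\dots,x_n]$ generated in degree at most $d$, and let $x$ be a point with $c=\lct_x(\cI)\leq B$, where $B$ is a positive integer. Then $c$ is the log canonical threshold, at some point, of the restriction of $\cI$ to an affine subspace of dimension at most $dc$. Moreover, the denominator of $c$ is at most $(3dB)^{8dB}$.
\end{thmB}

\subsection{Some applications}

\subsubsection{The strong monodromy conjecture}
This conjecture predicts that the real part of a pole of $\cZ_f$ is a root of $b_f$. A finer form also bounds the order of the pole by the multiplicity of the root. By (i) and (ii) of Theorem A, if either form holds for all the zeta functions of $F$ over $L$, then it holds for those of $f$ over $L$ in the half-plane $\Re(s)>-B$. The polynomial $F$ does not depend on $L$. So, for a given degree and a given half-plane, the conjecture is a statement about polynomials in at most $k_0$ variables.

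We do not prove the strong monodromy conjecture, Igusa's conjecture for exponential sums, or the equality of the motivic oscillation index and the minimal exponent conjectured in \cite{Ng}. We refer to \cite{Ng2} for recent work on Igusa's conjecture.

\subsubsection{$FRS$ morphisms}
A morphism is $FRS$ if it is flat and its non-empty fibers have rational singularities. The convolution $\varphi_1*\dots*\varphi_\ell$ of morphisms $\varphi_i:X_i\to\bA^r$ sends $(x_1,\dots,x_\ell)$ to $\sum_i\varphi_i(x_i)$. We call $\varphi:X\to\bA^r$ \emph{generating} if no geometric irreducible component of $X$ is mapped into an affine hyperplane. Following \cite{Ng}, we say that $(X,\varphi)$ has \emph{degree complexity} at most $(R,D)$ if $X$ is covered by affine open sets, each cut out in some affine space by at most $R$ polynomials of degree at most $D$, on which $\varphi$ is given by polynomials of degree at most $D$. The dimensions of these affine spaces are not restricted.

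Glazer and Hendel \cite{GH1,GH2} proved that long convolutions are $FRS$ when the sources are smooth; see also \cite{GHS}. Still for smooth sources, Nguyen showed that $\ell>2r(D^{R+1}-1)$ suffices \cite[Theorem D]{Ng}. He asked whether a bound of this kind exists for locally complete intersections with $r$-rational singularities \cite[Open Question 7.3]{Ng}. The answer is positive, and ordinary rational singularities are enough.

\begin{thmC}
Let $K$ be a field of characteristic zero and let $r,R,D$ be positive integers. For $1\leq i\leq\ell$, let $X_i$ be a non-empty locally complete intersection over $K$ and let $\varphi_i:X_i\to\bA^r_K$ be a generating morphism of degree complexity at most $(R,D)$. Put $\varphi=\varphi_1*\dots*\varphi_\ell$.
\begin{itemize}
\item[(i)] Suppose that
\[
\ell>r\,\big(6(R+1)^2D\big)^{16(R+1)^2D}.
\]
Then $\varphi$ is $FRS$ if and only if every $X_i$ has rational singularities.
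\item[(ii)] If $4\mid D$, there are a hypersurface $X\subset\bA^{D-1}$ of degree $D$ with rational singularities and a generating linear function $z:X\to\bA^1$ such that $z^{*\ell}$ is not $FRS$ for any $\ell\leq(D-1)^{D/2-1}$.
\item[(iii)] If the $X_i$ are smooth, $e\geq0$ is an integer and $\ell>(r+e)D^{R+1}$, then $\varphi$ is flat and its non-empty fibers have $e$-rational singularities.
\end{itemize}
\end{thmC}

For $e=0$, the bound in (iii) is optimal by \cite[Example 1.5]{Ng}.

\section{Preliminaries}

\subsection{Non-Archimedean local fields}
A $p$-adic field is a finite extension $L$ of $\mathbb Q_p$. We put $\ac(t)=t\varpi^{-\ord t}$. The norm of a vector is the maximum of the norms of its entries, and $\vol(\cO^n)=1$. We fix an additive character $\psi$ which is trivial on $\cO$ and non-trivial on $\varpi^{-1}\cO$. For an ideal $\fa$ with chosen generators, $|\fa(x)|$ is the norm of the vector of generators. Every finitely generated field of characteristic zero embeds in a $p$-adic field.

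\subsection{Singularities}
In this subsection the ground field is algebraically closed of characteristic zero and $V$ is a smooth variety. For a log resolution $h:Y\to V$ of an ideal $\fa$, we write
\[
\fa\cO_Y=\cO_Y\Big(-\sum N_iE_i\Big),\qquad K_{Y/V}=\sum(\nu_i-1)E_i .
\]
We use the following standard facts; see \cite[Chapter 9]{Laz} and \cite{Kol}.
\begin{itemize}
\item[(L1)] If the restriction of a pair $(V,\prod\fa_i^{c_i})$ to a smooth subvariety through $x$ is klt at $x$, then the pair is klt at $x$. In particular, restriction does not increase $\lct_x$.
\item[(L2)] The log canonical threshold is lower semicontinuous in families.
\item[(L3)] Multiplier ideals on $\bA^n$ commute with restriction to a general affine subspace.
\item[(L4)] If $(V,\prod\fa_i^{c_i})$ is defined over a $p$-adic field $L$ and is klt at $x\in V(L)$, then $\prod|\fa_i|^{-c_i}$ is integrable near $x$. This follows by changing variables on a log resolution.
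\end{itemize}

Let $Z\subset V$ be a reduced locally complete intersection of pure codimension $c\geq1$, and let $h$ be a log resolution of its ideal. Since $h$ factors through the blow-up of $Z$, each component of $Z$ gives a divisor $E_i$ which dominates it and has $(N_i,\nu_i)=(1,c)$. We call these divisors \emph{principal}.

\begin{prop}[Musta\c{t}\u{a} \cite{Mus}; see also {\cite[Corollary 2.3]{Ng}}]\label{rational}
The scheme $Z$ has rational singularities if and only if the principal divisors are pairwise disjoint and $\nu_i>cN_i$ for every other $E_i$.
\end{prop}

\begin{lem}\label{uniform}
Given $k$ and $d$, there is an integer $N(k,d)$ such that every non-zero polynomial of degree at most $d$ in $k$ variables, over any field $K$ of characteristic zero, has a log resolution over $K$ with all $N_i,\nu_i\leq N(k,d)$.
\end{lem}

\begin{proof}
These polynomials are parametrized by a $\mathbb Q$-variety. A log resolution over the generic point of an integral subvariety spreads out to a simultaneous log resolution over a dense open subset of that subvariety. We conclude by Noetherian induction.
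\end{proof}

\subsection{Forms of large rank}
For a form $H$ of positive degree over $K$, let $\rk(H)$ be the codimension of $\{\nabla H=0\}$ in $\bA^n_{\overline K}$. A non-zero linear form has rank $+\infty$, and the zero form has rank $0$. In degree at least $2$ these loci are cones containing the origin, so
\begin{equation}\label{subadd}
\rk(H+H')\leq\rk(H)+\rk(H')
\end{equation}
for forms of the same degree.

\begin{prop}\label{strength}
There is a function $\Lambda(d,t)$ with the following property. Over any field $K$ of characteristic zero, a form $H$ with $2\leq\deg H\leq d$ and $\rk(H)\leq t$ is a sum of at most $\Lambda(d,t)$ products of two forms of positive degree with coefficients in $K$.
\end{prop}

Over algebraically closed fields this is proved in \cite{AH} and \cite{KLP}, following \cite{Sch}. The passage from $\overline K$ to $K$ is a theorem of Bik, Draisma, Lampert and Snowden \cite{BDLS}, which bounds the strength over $K$ in terms of the degree and the strength over $\overline K$.

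\begin{lem}\label{regular}
Let $d\geq1$ and let $\kappa$ be a function from positive integers to positive integers. There is an integer $k_0$ such that every non-constant polynomial $f$ of degree at most $d$, over any field $K$ of characteristic zero, can be written as $F(g_1,\dots,g_k)$, where:
\begin{itemize}
\item[(a)] $k\leq k_0$, the $g_i$ are forms over $K$ with degrees between $1$ and $d$, and $F$ is a polynomial over $K$ of degree at most $d$;
\item[(b)] every non-trivial $\overline K$-linear combination of forms $g_i$ of the same degree has rank at least $\kappa(k)$.
\end{itemize}
\end{lem}

\begin{proof}
Start with the list of homogeneous components of $f$ of positive degree. Suppose that the current list $g_1,\dots,g_k$ violates (b) in degree $e$. If $e=1$, the linear forms in the list are dependent, and we discard a redundant one.

If $e\geq2$, the coefficient vectors of the combinations violating (b) span a non-zero Galois stable subspace. This subspace contains a non-zero $K$-rational vector. By \eqref{subadd}, the corresponding form $H$ has rank at most $k\kappa(k)$. Decompose $H$ by Proposition~\ref{strength}, and replace one $g_i$ occurring in $H$ by the factors in this decomposition.

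In both cases $f$ remains in the algebra generated by the list. Let $k_e$ be the number of forms of degree $e$ in the list. At each step $(k_d,\dots,k_1)$ decreases lexicographically, and each such vector has only finitely many possible successors, independently of $f$, $n$ and $K$. By K\"onig's lemma, the process stops at a list whose length is bounded in terms of $d$ and $\kappa$. Since the $g_i$ are homogeneous of positive degree, we can take $\deg F\leq d$.
\end{proof}

The locus of coefficient vectors violating (b) is constructible. Hence (b) persists over every algebraically closed extension of $K$.

\section{Bounds of exponential sums}

Theorems A and C rely on the same estimate. We begin with a form of Hensel's lemma.

\begin{lem}\label{hensel}
Let $G\in\cO[x_1,\dots,x_n]^c$, and let $\fj$ be the vector of $c\times c$ minors of its Jacobian matrix. For $e\geq0$, put $\Omega_e=\{x\in\cO^n\mid |\fj(x)|=q^{-e}\}$. Then the push-forward by $G$ of the Haar measure on $\Omega_e$ is invariant under translation by $\varpi^{2e+1}\cO^c$.
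\end{lem}

\begin{proof}
The set $\Omega_e$ is a union of cosets of $\varpi^{e+1}\cO^n$. On each coset, one fixed minor has order $e$. Freeze the variables which do not belong to this minor. If $J$ is the corresponding square matrix at a point $a$ of the coset, then
\[
G(a+\varpi^{e+1}z)=G(a)+\varpi^{e+1}J\big(z+\varpi P(z)\big)\qquad(z\in\cO^c),
\]
where $P$ has integral coefficients because $\varpi^eJ^{-1}$ does. The map $z\mapsto z+\varpi P(z)$ is an isometry of $\cO^c$ onto itself. So the push-forward is uniform on a coset of the lattice $\varpi^{e+1}J\cO^c$, which contains $\varpi^{2e+1}\cO^c$.
\end{proof}

\begin{prop}\label{basic}
Let $c\geq0$, $f\in\cO[x_1,\dots,x_n]^c$ and $g\in\cO[x_1,\dots,x_n]$. Let $\fj$ be the vector of $(c+1)\times(c+1)$ minors of the Jacobian matrix of $(f,g)$. For $\eta>0$, put
\[
M=\int_{\cO^n}\max\big(|f|,|\fj|^2\big)^{-c-\eta}\,|dx|\in(0,+\infty],
\]
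with $|f|=0$ if $c=0$. Then, for all $m\geq j\geq0$,
\[
q^{mc}\,\bigg|\int_{\{x\in\cO^n\mid\,|f(x)|\leq q^{-m}\}}\psi\big(\varpi^{-j}g(x)\big)\,|dx|\bigg|\leq q^{c+\eta}\,q^{-j\eta}\,M .
\]
\end{prop}

\begin{proof}
For $A\subset\cO^n$, let $M(A)$ be the integral defining $M$, restricted to $A$. Apply Lemma~\ref{hensel} to $G=(f,g)$. Partition $\cO^n$ into the sets $\Omega_e$ with $2e+1\leq m$ and the set $\Omega'=\{|\fj|^2\leq q^{-m}\}$.

If $2e+1<j$, then $t\mapsto\psi(\varpi^{-j}t)$ is non-trivial on $\varpi^{2e+1}\cO$. By invariance in the last coordinate, $\Omega_e$ contributes zero.

If $j\leq2e+1\leq m$, invariance in the first $c$ coordinates gives
\[
q^{mc}\vol\big(\Omega_e\cap\{|f|\leq q^{-m}\}\big)=q^{(2e+1)c}\vol\big(\Omega_e\cap\{|f|\leq q^{-2e-1}\}\big).
\]
On the last set, $\max(|f|,|\fj|^2)=q^{-2e}$. So this quantity is at most $q^{c-2e\eta}M(\Omega_e)\leq q^{c+\eta-j\eta}M(\Omega_e)$.

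Finally, $q^{mc}\vol(\Omega'\cap\{|f|\leq q^{-m}\})\leq q^{-m\eta}M(\Omega')$. Adding these bounds proves the claim.
\end{proof}

The ideal $(f)+\fj^2$ is modelled on the ideal $(f)+J_f^2$, which Cluckers, Koll\'ar and Musta\c{t}\u{a} \cite{CKM} used to detect rational singularities of hypersurfaces.

\section{Poles of Igusa local zeta functions}

The threshold estimate in the next lemma is the one used in \cite[Section 6]{Ng}.

\begin{lem}\label{gradient}
Let $g=(g_1,\dots,g_k)$ be forms of degrees between $1$ and $d$ over an algebraically closed field of characteristic zero. Suppose that every non-trivial linear combination of forms $g_i$ of the same degree has rank at least $\kappa\geq1$. Then $\lct_a\big(\nabla(y\cdot g)\big)\geq\kappa/d$ for every $y\neq0$ and every point $a$.
\end{lem}

\begin{proof}
The homogeneous part $H$ of highest degree of $y\cdot g$ is one of the combinations in the hypothesis. Let $e$ be its degree. If $e=1$, the gradient does not vanish and the threshold is infinite.

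Suppose that $e\geq2$. The polynomials $t^{e-1}\nabla(y\cdot g)(a+x/t)$ form a family which specializes to $\nabla H$ at $t=0$. By (L2), the threshold is at least $\lct_0(\nabla H)$. On a general linear subspace of dimension $\kappa$, the entries of $\nabla H$ are forms of degree $e-1$ whose only common zero is the origin. So they generate an ideal whose integral closure is the $(e-1)$-th power of the maximal ideal. By (L1), $\lct_0(\nabla H)\geq\kappa/(e-1)$.
\end{proof}

\begin{lem}\label{density}
Let $g$ be as in Lemma~\ref{gradient} and defined over a $p$-adic field $L$. Let $k<\eta<\kappa/(2d)$, and let $\Phi$ be a Schwartz--Bruhat function on $L^n$. Then $\mu=g_*(\Phi\,|dx|)$ has a density $\rho=\sum_{j\geq0}\rho_j$, where the $\rho_j$ are supported in a common compact set, $\rho_j$ is invariant under $\varpi^j\cO^k$, and
\[
\|\rho_j\|_\infty\leq Cq^{-j(\eta-k)}
\]
with $C$ independent of $j$.
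\end{lem}

\begin{proof}
Put $\widehat\mu(\xi)=\int\Phi(x)\psi(\xi\cdot g(x))\,|dx|$. We claim that
\begin{equation}\label{shell}
\int_{|\xi|=q^j}|\widehat\mu(\xi)|\,|d\xi|\leq Cq^{j(k-\eta)}\qquad(j\geq0).
\end{equation}
We may assume that $\Phi$ is the characteristic function of a ball $\Omega$. Rescale $\Omega$ to $\cO^n$ and clear the denominators of $g$; this only affects the constants. Write $\xi=\varpi^{-j}y$ with $|y|=1$. By Proposition~\ref{basic} with $c=0$, the left-hand side of \eqref{shell} is at most
\[
C'q^{j(k-\eta)}\int_{|y|=1}\int_\Omega|\nabla_x(y\cdot g)|^{-2\eta}\,|dx|\,|dy| .
\]
The double integral is finite by Lemma~\ref{gradient}, (L1), (L4) and compactness. This proves \eqref{shell}.

In particular, $\widehat\mu$ is integrable, so $\mu$ has a continuous density $\rho$. Let $\rho_0$ be the inverse Fourier transform of the restriction of $\widehat\mu$ to $\{|\xi|\leq1\}$. For $j\geq1$, define $\rho_j$ in the same way using $\{|\xi|=q^j\}$. The invariance is clear, and the bound follows from \eqref{shell}. The sum $\rho_0+\dots+\rho_j$ is the average of $\rho$ over cosets of $\varpi^j\cO^k$. So every $\rho_j$ is supported in $\operatorname{Supp}(\mu)+\cO^k$.
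\end{proof}

Next we bound the zeta function of $F$ in terms of the level of the test function.

\begin{lem}\label{level}
Let $F\in L[y_1,\dots,y_k]$ have a log resolution over $L$ with all $N_i,\nu_i\leq N'$. Put
\[
P(s)=\prod_{1\leq N,\nu\leq N'}(1-q^{-Ns-\nu})^k .
\]
Fix $\chi$, a compact set $S\subset L^k$ and a compact subset $T$ of $\{\Re(s)>-B\}$. There is a constant $C$ with the following property. If $\phi$ is supported in $S$ and invariant under $\varpi^j\cO^k$, where $j\geq0$, then $\cZ_F(s,\chi,\phi)$ has poles of order at most $k$, the function $P(s)\cZ_F(s,\chi,\phi)$ is entire, and
\[
|P(s)\cZ_F(s,\chi,\phi)|\leq C(j+1)^kq^{jkN'B}\|\phi\|_\infty\qquad(s\in T).
\]
\end{lem}

\begin{proof}
Let $h$ be the resolution. As in Igusa's proof of rationality, cover $h^{-1}(S)$ by finitely many disjoint charts isomorphic to $\cO^k$ on which
\[
F\circ h=u\prod t_i^{N_i},\qquad h^*dy=v\prod t_i^{\nu_i-1}dt,
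\]
with $|u|$, $|v|$ and $\chi(\ac u)$ constant and non-zero. We allow $N_i=0$. Since $h$ is Lipschitz on each chart, there is $j_0\geq0$ such that $\phi\circ h$ is invariant under $\varpi^{J}\cO^k$, where $J=j+j_0$.

Put $T_i=q^{-N_is-\nu_i}$. Up to the factor $\chi(\ac u)|u|^s|v|$, the contribution of a chart is $\sum_{a\in\mathbb N^k}\gamma(a)\prod T_i^{a_i}$, where
\[
\gamma(a)=\int_{(\cO^\times)^k}(\phi\circ h)(\varpi^{a_1}w_1,\dots,\varpi^{a_k}w_k)\prod\chi(w_i)^{N_i}\,|dw| .
\]
We have $|\gamma(a)|\leq\|\phi\|_\infty$, and $\gamma(a)$ does not depend on $a_i$ once $a_i\geq J$. Therefore the sum equals
\[
\sum_{a\in\{0,\dots,J\}^k}\gamma(a)\prod_iT_i^{a_i}\prod_{i:\,a_i=J}(1-T_i)^{-1}.
\]
If $N_i=0$, then $1-T_i$ is a non-zero constant. Since $|T_i|\leq q^{N'B}$ for $\Re(s)>-B$, all the assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem A]
With the notation of Lemma~\ref{uniform}, put
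\[
\eta(k)=k+kN(k,d)B+1,\qquad\kappa(k)=2d\big(\eta(k)+1\big).
\]
Lemma~\ref{regular} gives $k_0$ and a decomposition $f=F\circ g$ with $g=(g_1,\dots,g_k)$ and $k\leq k_0$. Put $N_0=\max_{k\leq k_0}N(k,d)$.

We first prove (i), working over $\overline K$. The log canonical threshold is at most the codimension. So, by Lemma~\ref{gradient}, the critical locus of $y\cdot g$ has codimension at least $\kappa(k)/d>2k$ for each $y\neq0$. Letting $y$ vary in $\mathbb P^{k-1}$, we see that the critical locus of $g:\bA^n\to\bA^k$ has codimension greater than $k$. Every component of a fiber of $g$ has codimension at most $k$. Hence it contains a point where $g$ is smooth, and its codimension is exactly $k$. Thus $g$ is flat. Its image is open, contains $0$, and is stable under scaling with the positive weights $\deg g_i$. So $g$ is surjective, and so is its restriction to its smooth locus. Local Bernstein--Sato polynomials are preserved by smooth pull-back, and the global one is their least common multiple. This gives $b_F\mid b_f$.

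Now fix $L$, $\chi$ and $\Phi$, and apply Lemma~\ref{density} with $\eta=\eta(k)$. For $\Re(s)>0$ we have
\[
\cZ_f(s,\chi,\Phi)=\int_{L^k}\rho(y)\,\chi(\ac F(y))\,|F(y)|^s\,|dy|=\sum_{j\geq0}\cZ_F(s,\chi,\rho_j).
\]
Take $P$ as in Lemma~\ref{level}, with $N'=N(k,d)$. By the choice of $\eta(k)$,
\[
|P(s)\cZ_F(s,\chi,\rho_j)|\leq C(j+1)^kq^{-j}
\]
on any compact subset of $\{\Re(s)>-B\}$. So
\[
P(s)\cZ_f(s,\chi,\Phi)=\sum_{j\geq0}P(s)\cZ_F(s,\chi,\rho_j)
\]
on this half-plane, and the series of holomorphic functions converges locally uniformly. The order of vanishing of the sum at $s_0$ is at least the smallest order of vanishing of its terms. This proves (ii), and (iii) follows from (ii) and Lemma~\ref{level}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ideals}]
Let $f_1,\dots,f_M$ be generators of $\cI$ of degree at most $d$, and put $W(x,y)=\sum_iy_if_i(x)$. Integrating first over $y\in\cO^M$ gives
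\[
\cZ_W(s,1,\Phi\otimes\mathbf 1_{\cO^M})=\frac{1-q^{-1}}{1-q^{-1-s}}\,\cZ_\cI(s,\Phi).
\]
Apply Theorem A to $W$, with the parameters $d+1$ and $B+1$. Take $e=k_0$, $N=N_0!$ and $\Sigma=\{a/b\mid1\leq a,b\leq N_0\}$. This proves (i), even for $\Re(s_0)>-B-1$.

Assertion (ii) follows from the partial fraction decomposition of
\[
\sum_{m\geq0}q^{-mn}\,\#X(\cO/\varpi^m)\,q^{-ms}=\frac{1-q^{-s}\cZ_\cI(s,\mathbf 1_{\cO^n})}{1-q^{-s}},
\]
whose singularity at $q^{-s}=1$ is removable. For (iii), by \cite[Definition 3.3 and Corollary 3.12]{Ng}, a non-zero motivic oscillation index is a lower limit of numbers, each of which is $+\infty$ or the negative of the real part of a pole. So (iii) follows from (i).
\end{proof}

\section{Log canonical thresholds in bounded degree}

The first half of the following proof is a classical use of vanishing theorems on projective space, in the tradition of Skoda and Esnault--Viehweg; compare \cite[Chapter 10]{Laz}.

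\begin{proof}[Proof of Theorem B]
We may assume that $K=\mathbb C$. Choose a neighbourhood $U$ of $x$ on which all the local thresholds of $\cI$ are at least $c$. Let $W$ be an irreducible component, passing through $x$, of the zero locus of the multiplier ideal $\cJ(\cI^c)$. Let $k$ be its codimension.

A general affine subspace $H$ of dimension $k$ meets $W\cap U$ in a non-empty finite set, disjoint from the other components. Let $w$ be a point of this set. By (L3), we have $\lct_w(\cI|_H)=c$, and $w$ is an isolated zero of $\cJ((\cI|_H)^c)$.

Homogenize the generators of $\cI|_H$ to degree $d$. They define an ideal sheaf $\fa$ on $\mathbb P^k$ such that $\fa(d)$ is globally generated. Let $T$ be the zero scheme of $\cJ(\fa^c)$. Suppose that $k>dc$. Nadel's vanishing theorem \cite[Section 9.4]{Laz} gives
\[
H^1\big(\mathbb P^k,\cO_{\mathbb P^k}(-1)\otimes\cJ(\fa^c)\big)=0 .
\]
Then $H^0(T,\cO_T(-1))=0$, which is impossible because $T$ has an isolated point. Hence $k\leq dc$.

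Let $P$ be a product of $k+1$ general linear combinations of the generators of $\cI|_H$. Its degree is at most $\delta=d(k+1)$. Since $c\leq k$, we have $\lct_w(P)=c/(k+1)$ by \cite[Section 9.2]{Laz}. So $-c/(k+1)$ is a root of $b_P$ \cite[Theorem 10.6]{Kol}. By the theorem of Malgrange and Kashiwara \cite{Mal}, $\zeta=\exp(2\pi ic/(k+1))$ is an eigenvalue of monodromy on the cohomology of some local Milnor fiber of $P$.

This Milnor fiber is defined in $\mathbb R^{2k}$ by the inequality $-|P-t|^2\geq0$ and the inequality of a closed ball. Their degrees add up to at most $2\delta+2$. By \cite[Theorem 3]{Mil}, the sum of its Betti numbers is at most $(2\delta+3)^{2k}$.

Let $M$ be the order of $\zeta$. The denominator of $c$ divides $M$. The monodromy is defined over $\mathbb Q$, so $[\mathbb Q(\zeta):\mathbb Q]\leq(2\delta+3)^{2k}$. Since $k\leq dB$, we obtain
\[
M\leq2[\mathbb Q(\zeta):\mathbb Q]^2\leq2(2\delta+3)^{4k}\leq2(7d^2B)^{4dB}\leq(3dB)^{8dB}.\qedhere
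\]
\end{proof}

\section{$FRS$ morphisms with singular sources}

The hypotheses and conclusions of Theorem C are insensitive to extension of the ground field. So we assume that $K$ is algebraically closed, and we check the conclusions at $K$-points. Put
\[
Q=\big(6(R+1)^2D\big)^{16(R+1)^2D}.
\]

\begin{lem}\label{gap}
Let $0\leq c\leq R$, and let $f_1,\dots,f_c,g$ be polynomials of degree at most $D$. Suppose that, near a point $x$, the $f_i$ define a complete intersection $X\ni x$ of codimension $c$ with rational singularities, on which $g$ is not constant. Let $\fj$ be the ideal of $(c+1)\times(c+1)$ minors of the Jacobian matrix of $(f,g)$. Then
\[
\lct_x\big((f)+\fj^2\big)\geq c+1/Q .
\]
\end{lem}

\begin{proof}
Since $X$ is normal, we may shrink the ambient space so that $X$ is irreducible. At a general point of $X$, the differentials $df_1,\dots,df_c,dg$ are independent. So some minor $\Delta$ does not vanish identically on $X$. Put $\fa=(f,\Delta^2)$. It suffices to bound $\lct_x(\fa)$, and we may assume that $\Delta(x)=0$.

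We claim that $\lct_x(\fa)>c$. This is clear if $c=0$. Otherwise, take a common log resolution of $(f)$ and $\fa$. A divisor $E_i$ with $\ord_{E_i}(\fa)>0$ is not principal for $X$, because $\Delta$ vanishes along it. Proposition~\ref{rational} gives $\nu_i>c\ord_{E_i}(f)\geq c\ord_{E_i}(\fa)$, and the claim follows.

The ideal $\fa$ has $c+1$ generators, so $\lct_x(\fa)\leq R+1$. These generators have degree at most $2(R+1)D$. By Theorem B, the denominator of $\lct_x(\fa)$ is at most $Q$.
\end{proof}

The next lemma is a local variant of the criteria of Aizenbud--Avni \cite{AA} and Glazer \cite{Gl}.

\begin{lem}\label{volume}
Let $\fb\neq0$ be an ideal generated by $c\geq1$ polynomials over $K$ which vanish at $x$. There is a finitely generated subfield $K_0\subset K$, over which $x$ and the generators are defined, with the following property. Suppose that, for some $p$-adic field $L\supset K_0$ and some neighbourhood $\Omega$ of $x$ in $L^n$,
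\begin{equation}\label{volbound}
\vol\{z\in\Omega\mid|\fb(z)|\leq q^{-m}\}=O(q^{-cm}).
\end{equation}
Then, near $x$, the ideal $\fb$ defines a complete intersection $Z$ of codimension $c$ with rational singularities.
\end{lem}

\begin{proof}
Let $h$ be a log resolution of $\fb$. After shrinking the ambient space around $x$, we may assume that every $E_i$ and every non-empty $E_i\cap E_j$ meets $h^{-1}(x)$. Choose $K_0$ so that $h$ and the $E_i$ are defined over $K_0$, and each of these sets has a $K_0$-point above $x$.

Near such a point of $E_i$, there are $L$-points of $E_i$ which lie on no other divisor and map into the interior of $\Omega$. If $N_i>0$, integration near one of them bounds the volume in \eqref{volbound} from below by a positive multiple of $q^{-m\nu_i/N_i}$. Hence $\nu_i\geq cN_i$ for all $i$. If two divisors with $\nu_i=cN_i$ met, the same computation along their intersection would give a positive multiple of $mq^{-cm}$. So these divisors are pairwise disjoint.

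Since $\lct(\fb)\geq c$, every component of $Z$ has codimension $c$. Next, $Z$ is generically reduced. Otherwise, the restriction of $\fb$ to a general $c$-dimensional affine subspace would be contained, at some point and in suitable coordinates, in $(z_1,\dots,z_{c-1},z_c^2)$. This ideal has threshold $c-\frac12$, contradicting (L3). Being Cohen--Macaulay, $Z$ is reduced.

By the connectedness theorem of Koll\'ar and Shokurov \cite[Theorem 7.4]{Kol}, the union of the $E_i$ with $\nu_i=cN_i$ is connected near every fiber of $h$. These divisors are pairwise disjoint, and every fiber over $Z$ meets a principal one. So all of them are principal, and Proposition~\ref{rational} applies.
\end{proof}

\begin{proof}[Proof of (i) of Theorem C]
If $\varphi$ is $FRS$, then $\prod X_i$ has rational singularities by Elkik's theorem \cite{Elk}, and hence so does every $X_i$. We prove the converse at a point $x=(x_1,\dots,x_\ell)$.

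\textbf{Step 1:} \emph{Local equations.}
Near $x_i$, the variety $X_i$ is cut out in some $\bA^{n_i}$ by a regular sequence $f_i$ of length $c_i\leq R$. By Nakayama's lemma, we can choose it among the given equations. After a translation, we may assume that $\varphi_i(x_i)=0$. The fiber through $x$ is then defined near $x$ by the ideal
\[
\fb=\big(f_1,\dots,f_\ell,\ \varphi_1+\dots+\varphi_\ell\big),
\]
which has $c=r+\sum c_i$ generators. Take $K_0$ as in Lemma~\ref{volume}, enlarge it so that all our data are defined over it, and embed it in a $p$-adic field $L$.

\textbf{Step 2:} \emph{An integrability statement.}
Choose $\eta$ with $r/\ell<\eta<1/Q$. On $\bA^{n_i}\times\bA^r$, let $\fj_i$ be the ideal of $(c_i+1)\times(c_i+1)$ minors of the Jacobian matrix of $(f_i,y\cdot\varphi_i)$ with respect to the first $n_i$ variables. Put $\fa_i=(f_i)+\fj_i^2$.

Let $y_0\in L^r$ be non-zero. Since $\varphi_i$ is generating, $y_0\cdot\varphi_i$ is not constant on $X_i$ near $x_i$. By Lemma~\ref{gap}, applied over $\overline L$, the pair $(\bA^{n_i},(\fa_i|_{y=y_0})^{c_i+\eta})$ is klt at $x_i$. A product of klt pairs is klt. So, by (L1), the pair
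\[
\Big(\prod_i\bA^{n_i}\times\bA^r,\ \prod_i\fa_i^{c_i+\eta}\Big)
\]
is klt at $(x,y_0)$. By (L4) and the compactness of $\{|y|=1\}$, there are balls $\Omega_i\ni x_i$ such that
\begin{equation}\label{finite}
\int_{|y|=1}\prod_{i=1}^\ell M_i(y)\,|dy|<+\infty,\qquad M_i(y)=\int_{\Omega_i}\max\big(|f_i|,|\fj_i|^2\big)^{-c_i-\eta}\,|dz_i| .
\end{equation}
We rescale the variables, clear the denominators of the $f_i$, and multiply all the $\varphi_i$ by one non-zero constant. This preserves \eqref{finite}, and it allows us to assume that $\Omega_i=\cO^{n_i}$ and that all the polynomials are integral.

\textbf{Step 3:} \emph{The volume estimate.}
By orthogonality of characters,
\[
q^{mc}\vol\Big\{z\in\prod\Omega_i\ \Big|\ |\fb(z)|\leq q^{-m}\Big\}=\int_{|\xi|\leq q^m}\prod_{i=1}^\ell\bigg(q^{mc_i}\int_{\Omega_i\cap\{|f_i|\leq q^{-m}\}}\psi(\xi\cdot\varphi_i)\,|dz_i|\bigg)|d\xi| .
\]
For $0\leq j\leq m$, write $\xi=\varpi^{-j}y$ with $|y|=1$, and apply Proposition~\ref{basic} to each factor. By \eqref{finite}, the shell $|\xi|=q^j$ contributes $O(q^{j(r-\ell\eta)})$, uniformly in $m$. The integrand is constant on $\{|\xi|\leq1\}$, so this ball contributes $O(1)$. Since $\ell\eta>r$, the total is bounded independently of $m$.

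By Lemma~\ref{volume}, the fiber has rational singularities and codimension $r$ in $\prod X_i$ near $x$. As $\prod X_i$ is Cohen--Macaulay, $\varphi$ is flat at $x$.
\end{proof}

\begin{proof}[Proof of (ii) of Theorem C]
Put $a=D-1$ and $k=D/2-1$, so that $k$ is odd. Let $X\subset\bA^{2k+1}$ be defined by
\[
P=\Big(\sum_{i<k}x_i^ax_{i+1}+x_k^a\Big)+\Big(\sum_{i<k}y_i^ay_{i+1}+y_k^{D/2}\Big)+z^D .
\]
At a critical point of $P$, the equations $x_i\,\partial P/\partial x_i=0$ show successively that all the monomials in the first bracket vanish. So $x_k=0$, and the equations $\partial P/\partial x_i=0$ then give $x_{k-1}=\dots=x_1=0$. The same applies to the $y_i$. Thus $P$ has an isolated singularity.

The polynomial $P$ is weighted homogeneous of degree $1$ for the positive weights
\[
w(z)=\frac1D,\qquad w(x_i)=\frac1D+\frac{(-a)^{i-k}}{aD},\qquad w(y_i)=\frac1D+\frac{(-a)^{i-k}}{D}.
\]
Their sum is
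\[
\frac{2k+1}{D}+\frac1a\sum_{j=0}^{k-1}(-a)^{-j}=1+\frac{1}{Da^k}.
\]
For a positively graded complete intersection, rational singularities force the sum of the weights to exceed the sum of the degrees of the equations. For a normal isolated singularity, the converse also holds \cite{Fl,Wa}. So $X$ has rational singularities, and $z$ is not constant on it.

The fiber of $z^{*\ell}$ over $0$ is a graded complete intersection, with $\ell$ equations of degree $1$ and one of degree $1/D$. If it has rational singularities, then
\[
\ell\Big(1+\frac1{Da^k}\Big)>\ell+\frac1D ,
\]
that is, $\ell>a^k$.
\end{proof}

\begin{proof}[Proof of (iii) of Theorem C]
If $D=1$, then every $\varphi_i$ is smooth and there is nothing to prove. So assume that $D\geq2$, and hence $\ell>2r$. For $y\neq0$, the critical locus of $y\cdot\varphi$ has codimension at least $\ell$. So the critical locus of $\varphi$ has codimension at least $\ell-r+1>r$. It follows that $\varphi$ is flat with reduced fibers.

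Let $Z=\varphi^{-1}(b)$ be non-empty. By \cite[Theorem 1.1]{CDMO}, its minimal exponent $\tilde\alpha(Z)$ is that of the function $W=y\cdot(\varphi-b)$ on $\{y\neq0\}$. A singular point $(x,y)$ of $W$ has $x\in Z$. At $x_i$, the function $y\cdot(\varphi_i-\varphi_i(x_i))$ vanishes to some order $m_i\leq D^{R+1}$, by the B\'ezout estimate in \cite[Section 5]{Ng}.

Fix $y$ and restrict $W$ to a product of general smooth curves through the $x_i$. In suitable analytic coordinates, it becomes $\sum t_i^{m_i}$, whose minimal exponent is at least $\sum1/m_i$. Restriction does not increase the minimal exponent \cite[Theorem E]{MP}. Hence $\tilde\alpha(Z)\geq\ell/D^{R+1}>r+e$. By \cite{CDM}, this means that $Z$ has $e$-rational singularities.
\end{proof}

\section{Some open questions}

Theorem B suggests that the integer $k_0$ of Theorem A is far from optimal.

\begin{Op}
Let $f$ have degree $d$, and let $-\alpha$ be the real part of a pole of a local zeta function of $f$. Does $-\alpha$ already occur for a polynomial of degree at most $d$ in at most $d\alpha$ variables?
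\end{Op}

In view of the strong monodromy conjecture, one may also look for a counterpart of Corollary~\ref{ideals} on the geometric side.

\begin{Op}
As $f$ runs over the complex polynomials of degree at most $d$ in any number of variables, do the polynomials $b_f$ have only finitely many distinct roots in $[-B,0)$?
\end{Op}

\end{document}
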